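# Partial and eventual BV regularity for one-dimensional isentropic gas dynamics with arbitrary bounded data

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every γ > 1 and all bounded initial data, vacuum allowed, we construct a global entropy solution of the one-dimensional isentropic Euler equations that is locally BV outside the vacuum and a singular set of locally finite length. For periodic data, and for finite-energy perturbations of a non-vacuum state, both exceptional sets disappear in finite time. In the periodic case the total variation then decays like 1/t. This extends the Glimm–Lax decay theorem to data of any size. The main step is an ε-regularity theorem.

## 1. Introduction

We consider

$$\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=0,\qquad p=\frac{\theta^2}{\gamma}\rho^\gamma,\quad \theta=\frac{\gamma-1}{2}>0. \tag{1}$$

The constant in $p$ is a normalization. Write $U=(\rho,\rho u)$, $h=\rho^\theta$, $w=u+h$ and $z=u-h$. The set $K_A=\{|u|+h\le A\}$ is compact and convex, and contains the vacuum $U=0$.

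We write TV for the total variation of $(u,h)$ in $x$. The open space-time square with center $P$ and half-side $r$ is $B_r(P)$, and $\langle F\rangle_{P,r}$ is the mean of $F$ over it.

Let $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$, and let $d\mu=c_\lambda(1-s^2)^\lambda ds$ be a probability measure on $(-1,1)$. The weak entropy pairs are

$$\eta_g=\rho\int g(u+sh)\,d\mu,\qquad q_g=\rho\int (u+\theta sh)\,g(u+sh)\,d\mu .$$

An *entropy solution* is a function with values in some $K_A$ such that $\partial_t\eta_g+\partial_xq_g\le0$ for all convex $g\in C^2$. We use its weakly time-continuous representative. The choice $g=\xi^2/2$ gives the energy pair $(\eta_*,q_*)$ and the dissipation measure $D=-\partial_t\eta_*-\partial_xq_*$. We put $\eta(U|U')=\eta(U)-\eta(U')-\nabla\eta(U')\cdot(U-U')$.

### Previous results

Do solutions with large data have bounded variation, and do they stay away from vacuum? Ghoshal, Haspot and Jana [15] raise these questions for the Euler–Poisson system and stress that compensated compactness answers neither. They obtain BV solutions on $[0,T]$ when $\gamma-1$ is small in terms of $T$ and the data. The restriction on $\gamma$ is already present for (1), where the following is known.

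**BV solutions.** Global BV solutions exist if the initial variation is small (Glimm [16]), or if its product with $\gamma-1$ is small (Nishida–Smoller [22]). Glimm and Lax [17] showed that data of *small oscillation* about a non-vacuum state give solutions that are instantly locally BV and, if periodic, decay like $1/t$; see also [3]. No BV bound is known for general large data. Bressan, Chen and Zhang [5] showed that interaction estimates alone cannot give one.

**Arbitrary bounded data.** Entropy solutions exist by compensated compactness [14, 13, 21, 20].

- For $\gamma=3$ there are results on fractional regularity, traces and semicontinuity [21, 18, 2].
- For genuinely nonlinear systems, which excludes vacuum, solutions have vanishing mean oscillation off a set of dimension at most one [1], and strong traces [24].
- Periodic solutions decay in $L^p$, $p<\infty$, with no known rate (Chen–Frid [10]). Further decay results are in [25, 23], and [23] states decay in $L^\infty$ as an open problem.

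None of these gives a BV bound, or a positive lower bound for the density, on any open set.

### The new result

**Theorem.** Let $\gamma>1$, $A>0$, and let $U_0:\mathbb R\to K_A$ be measurable. There is a global entropy solution $U$ with data $U_0$ and values in $K_A$ that has the following properties.

**(a) ε-regularity.** For all $\rho_0,\omega>0$ there is $\varepsilon=\varepsilon(\gamma,A,\rho_0,\omega)>0$ such that the following holds. Suppose $B_r(P)\subset\{t>0\}$, $\bar U\in K_A$, $\bar\rho\ge\rho_0$, and
$$\langle|U-\bar U|\rangle_{P,r}\le\varepsilon .$$
Then $|U-\bar U|\le\omega$ on $B_{\vartheta r}(P)$, and $\mathrm{TV}\le C$ on each horizontal section of that square. Here $\vartheta,C>0$ depend only on $\gamma$ and $A$.

**(b) Partial regularity.** Let $\mathcal V$ be the closed set of points where $\operatorname{ess\,liminf}\rho=0$. Then $\rho=0$ a.e. on $\mathcal V$. The open set $\{t>0\}\setminus\mathcal V$ contains a relatively closed set $\Sigma$, whose $\mathcal H^1$ measure is locally finite there, such that $U$ is locally BV outside $\mathcal V\cup\Sigma$.

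**(c) Periodic data.** Let $U_0$ have period $L$ and mean density $\bar\rho>0$. For all $t\ge C(\gamma,A,\bar\rho)L$,
$$\rho(t,\cdot)\ge\bar\rho/2,\qquad \mathrm{TV}(U(t);\text{one period})\le C_\gamma\,L/t ,$$
where $C_\gamma$ depends only on $\gamma$.

**(d) Finite energy.** Let $\bar U\in K_A$, $\bar\rho>0$ and $E=\int\eta_*(U_0|\bar U)\,dx<\infty$. There is $C=C(\gamma,A,\bar\rho)$ such that, for $t>CE$,
$$\rho(t,\cdot)\ge\bar\rho/2,\qquad \mathrm{TV}(U(t);[x,y])\le C\Big(1+\frac{y-x}{t}\Big).$$
Moreover $\|U(t)-\bar U\|_{L^\infty}\to0$. If $U_0=\bar U$ outside an interval of length $L$, then $\mathrm{TV}(U(t);\mathbb R)\le C$ for $t\ge CL$.

These are analogues of the theorems of Leray [19] and Caffarelli–Kohn–Nirenberg [7] for the Navier–Stokes equations.

The theorem concerns the solutions constructed below, not every entropy solution. It does not assert bounded variation across $\Sigma$, which may contain the large shocks. The problem of BV bounds for all times therefore remains open. We do not treat the source terms of [15].

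### Method

We use a scheme that follows the Glimm–Lax solution where the oscillation is small and uses Godunov averaging elsewhere (§2). We then prove a Liouville theorem for solutions without dissipation (§3). As in [1], it follows curves carried by entropies. Because of the vacuum, only weak entropies are available.

The Liouville theorem carries small mean oscillation down to the mesh scale at a well-chosen time, and the Glimm–Lax theory carries pointwise smallness back up (§4). This can fail only at pockets of low density. We show that such pockets would form a backward chain that violates conservation of momentum.

## 2. The scheme

Besides translations and dilations of $(t,x)$, system (1) is invariant under reflection, Galilean transformations, and $(x,u,h)\mapsto(sx,su,sh)$.

Call a function *$\delta$-flat* if $|u-\bar u|+|h-\bar h|\le\delta\bar h$ for some constant state with $\bar h>0$. Data given on an interval are extended to $\mathbb R$ by one of their values.

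### 2.1 Quoted results

By the symmetries, the constants in (F3)–(F5) depend only on $\gamma$.

**(F1)** If $g$ is convex, then $\eta_g$ is convex in $U$. A Riemann problem with data in $K_A$ has a self-similar BV entropy solution with values in $K_A$ [21, 11].

**(F2)** Let $U_n$ take values in $K_A$. If $\partial_t\eta_g(U_n)+\partial_xq_g(U_n)$ is precompact in $H^{-1}_{loc}$ for every $g\in C^2$, then $U_n$ is precompact in $L^1_{loc}$ [14, 13, 21, 20, 11].

**(F3)** There are $\delta_*,C_0>0$ such that $\delta$-flat data with $\delta\le\delta_*$ have a global entropy solution $V\in C([0,\infty);L^1_{loc})$. It is $C_0\sqrt\delta$-flat about the same state, and
$$\mathrm{TV}(V(t);[x,y])\le C_0\Big(\frac{y-x}{t}+\sqrt\delta\,\bar h\Big).$$
See [17, 3], and [6, 12] for this formulation. We call $V$ a *GL solution*.

**(F4)** There are $m_*,\Lambda_0>0$ with the following property. Let $V$ be a GL solution, $s\ge0$, and $\mathrm{TV}(V(s);I)\le m_*\bar h$. In the triangle with base $\{s\}\times I$ and side speeds $\bar u\pm\Lambda_0\bar h$, $V$ equals the standard small-BV solution with data $V(s)|_I$. This is weak–BV uniqueness [9], in the local form of [8, Theorem 1] and [12].

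**(F5)** For a standard small-BV solution, the positive waves in an interval $J$ at time $t$ have total strength at most $C(|J|/(t-s)+Q(s))$ for $s<t$. Here $Q$ is Glimm's quadratic interaction potential [4, Theorem 10.3].

The velocity increases across positive waves and decreases across negative ones, by amounts comparable to their strengths. So (F4) and (F5) give the following estimate. If $V$ is a GL solution and $\mathrm{TV}(V(t-r);[x-r,x+r])\le m\bar h$ with $m\le m_*$, then
$$\mathrm{TV}(V(t);[y_1,y_2])\le C_1\Big(\frac{y_2-y_1}{r}+m^2\bar h+|u(t,y_2)-u(t,y_1)|\Big) \tag{2}$$
for continuity points $y_1<y_2$ of $V(t)$ in the triangle of (F4).

Decrease $\delta_*$ so that $C_0\sqrt{\delta_*}<\min\{m_*/8,\,1/(2C_1)\}$. By scaling, we fix $A=A(\gamma)$ so small that all Riemann wave speeds, and all speeds $\bar u\pm\Lambda_0\bar h$ arising from data in $K:=K_A$, lie in $[-\frac14,\frac14]$.

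All GL solutions below have data in $K$. They stay in $K$, by the entropy inequality for $g=(|\xi|-A)_+^3$.

**Lemma 1.** If the data of two GL solutions agree and have bounded variation on $[a,b]$, then the solutions agree for $a+t/4<x<b-t/4$.

*Proof.* Suppose they agree up to time $s$. Their common section at time $s$ is BV and has small jumps. It is therefore covered by finitely many overlapping intervals to which (F4) applies, so the solutions agree slightly beyond $s$. Continuity in $L^1_{loc}$ completes the argument. ∎

**Lemma 2.** For $\rho_*,\omega>0$ there is $\varepsilon>0$ with the following property. If $V$ is a GL solution, $U'\in K$, $\rho'\ge\rho_*$, and $\int_0^1\int_{-3/4}^{3/4}|V-U'|\le\varepsilon$, then $|V(1,x)-U'|\le\omega$ for $|x|\le\frac12$.

*Proof.* Take sequences $V_n,U'_n$ for which the integral tends to zero. The numbers $\bar h_n$ are bounded above and away from zero. By (F3) and the equation, the $V_n$ are uniformly Lipschitz in time into $L^1_{loc}$ away from $t=0$. Thus $V_n(t)-U_n'\to0$ in $L^1(-\frac34,\frac34)$, locally uniformly for $t\in(0,1]$. Define
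$$m=\sup_F\ \lim_{r\to0}\ \limsup_{n}\ \sup_{(t,x)\in F}\ \mathrm{TV}(V_n(t);[x-r,x+r])/\bar h_n ,$$
where $F$ runs over the compact subsets of $(0,1]\times(-\frac34,\frac34)$. By (F3), $m\le C_0\sqrt{\delta_*}$.

Apply (2) with a fixed small $r$. For $r'\ll r$, choose $y_1\in[x-2r',x-r']$ and $y_2\in[x+r',x+2r']$ at which $V_n(t)-U_n'$ tends to zero. Letting $n\to\infty$, then $r'\to0$, then $r\to0$ gives $m\le C_1m^2$. Hence $m=0$, and the $L^1$ convergence is locally uniform. ∎

### 2.2 Construction

Choose $\delta_0\le\delta_*/2$ so small that averages of $\delta_0$-flat functions are $2\delta_0$-flat about the same state. Choose $\delta_1\le\delta_0$ with $C_0\sqrt{\delta_1}\le\delta_0$.

For a mesh $\ell>0$ put $t_n=n\ell$ and $x_j=j\ell$. At $t=0$, replace $U_0$ by its averages on the cells $(x_j,x_{j+1})$. At a later time $t_n$, treat each cell as follows.

- If $U(t_n-)$ is $\delta_0$-flat on the union of the cell and its two neighbors, *keep* the cell unchanged.
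- Otherwise, replace $U(t_n-)$ on the cell by its average.

Next solve a local problem at each node $x_j$, using the data on its two adjacent cells. If both were averaged, take the Riemann solution. Otherwise the data are $2\delta_0$-flat and BV, and we take a GL solution.

By Lemma 1 and the speed bound, neighboring local solutions agree on the middle half of their common cell until $t_{n+1}$. They therefore glue to an entropy solution on the strip $t_n\le t<t_{n+1}$. It takes values in $K$ and equals the local solution at $x_j$ for $|x-x_j|<3\ell/4$. Its final trace is locally BV, so the construction continues.

We call the result, or a translate of it, a *grid solution*. Dilations of grid solutions are grid solutions. All squares below are assumed to lie in the solution's domain.

**Lemma 3.** Suppose a grid solution $U$ is $\delta_1$-flat on $[a,b]$ at a grid time $t_n$. Let $V$ be the GL solution starting from these data at $t_n$. Then $U=V$ on
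$$\{t\ge t_n,\quad a+2\ell+2(t-t_n)<x<b-2\ell-2(t-t_n)\}.$$

*Proof.* Suppose $U=V$ on a block of cells at some grid time. By Lemma 1 and (F4), they agree during the next step, except possibly in the outer half of each end cell. Since $V$ is $\delta_0$-flat, all cells of the block are then kept, except possibly two at each end. Now use induction. ∎

### 2.3 Compactness

We follow the standard argument of [13]. Let $U^\pm=U(t_n\pm)$. For $g\in C^2$,
$$\partial_t\eta_g(U)+\partial_xq_g(U)=-D_g-R_g,\qquad R_g=\sum_n\delta_{t_n}\,\nabla\eta_g(U^+)\cdot(U^--U^+).$$
Here $D_g$ is the dissipation inside the strips plus the measures $\eta_g(U^-|U^+)\,dx$ on the lines $t=t_n$. A cell with $U^+=0$ has $U^-=0$ and contributes nothing.

Put $D=D_{\xi^2/2}$. By (F1), $|D_g|\le C_gD$. The term $R_g$ has zero integral on each cell, so integration over whole cells gives $D(B_r)\le Cr$ for $r\ge\ell$.

On $K$ we have $|U-U'|^d\le C\eta_*(U|U')$ with $d=\max\{2,\gamma\}$. For $\ell\le1$, Hölder's inequality gives
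$$\sum_n\int_{B_r\cap\{t=t_n\}}|U^--U^+|\,dx\le C_r\,\ell^{1/d-1}D(B_r)^{1/d}. \tag{3}$$

Call an entropy solution *nondissipative* if $\partial_t\eta_g+\partial_xq_g=0$ for all $g\in C^2$.

**Lemma 4.** Let $U_n$ be grid solutions with meshes $\ell_n\le1$, or entropy solutions with values in $K$, for which we set $\ell_n=0$.

1. If $\ell_n\to0$, then on any common open domain a subsequence converges in $L^1_{loc}$ to an entropy solution, and $D_n$ converges weakly to its dissipation measure.
2. If the domains exhaust $\mathbb R^2$ and $D_n\to0$ locally, then a subsequence converges in $L^1_{loc}$ to a nondissipative solution.

*Proof.* Fix $\alpha\in(1-1/d,1)$. The gradient $\nabla\eta_g$ is bounded on $K\setminus\{0\}$. Cancellation on each cell and (3) bound $R_g$, locally in the dual of $C^\alpha$, by $C\ell^{\alpha+1/d-1}D^{1/d}$. This tends to zero in both cases.

The measures $D_g$ are locally bounded. The entropy productions are thus precompact in $W^{-1,s}_{loc}$ for some $s>1$. They are also bounded in $W^{-1,\infty}$, so interpolation gives precompactness in $H^{-1}_{loc}$. Apply (F2) and pass to the limit. ∎

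## 3. Nondissipative solutions

### 3.1 Curves carried by an entropy

**Lemma 5.** Let $\eta\ge0$ and $q$ be bounded functions on $B_R$, $R\le\infty$, with $|q|\le\Lambda\eta$, $\Lambda\ge1$, and $\eta_t+q_x=0$. Let $\Psi$ be Lipschitz, with
$$\eta\Psi_t+q\Psi_x\ge\nu\eta,\qquad \nu>0 .$$
Through each $P\in B_{R/2}\cap\operatorname{supp}\eta$ there is a $\Lambda$-Lipschitz curve $x=\Gamma(t)$, $|t-t_P|<R/(4\Lambda)$, along which $\Psi-\nu t$ is nondecreasing. In particular, if $R=1$ and $\operatorname{osc}\Psi<\nu/(2\Lambda)$, then $\eta=0$ on $B_{1/2}$.

*Proof.* Let $\Phi$ be the *potential* of the pair, defined by $\Phi_x=\eta$ and $\Phi_t=-q$. Since $|\Phi_t|\le\Lambda\Phi_x$, each level set of $\Phi$ is a region between two $\Lambda$-Lipschitz graphs. For all but countably many levels $y$ it is a single graph $\Gamma_y$.

Let $N$ be a small square around $P$. Then $\Phi(N)$ has nonempty interior. For $0\le\psi\in C^1_c$ supported in that interior, the field $\psi(\Phi)(\eta,q)$ is divergence free. Therefore
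$$\frac{d}{dt}\int\Psi(t,\Gamma_y(t))\,\psi(y)\,dy=\frac d{dt}\int\Psi\,\psi(\Phi)\,\eta\,dx\ge\nu\int\psi\,dy .$$
So $\Psi-\nu t$ is nondecreasing along almost every $\Gamma_y$. Shrink $N$ to $P$ and use the Arzelà–Ascoli theorem. ∎

Let $(\eta_k,q_k)$ be the pair generated by $g=(\xi-k)_+^3$. For $\rho>0$, $\eta_k$ is positive exactly when $w>k$. Its speed $\sigma_k=q_k/\eta_k$ is the mean of $u+\theta sh$ with weight $(u+sh-k)_+^3\,d\mu$.

For $j<k$, the ratio of the weight for $k$ to the weight for $j$ increases with $s$. Hence $\sigma_k>\sigma_j$. When $h>0$, $\sigma_k$ extends continuously to $w=k$, with value $u+\theta h>\sigma_j$. By compactness, for each $h_1>0$ there is $\nu>0$ such that
$$q_k\eta_j-q_j\eta_k\ge0\ \text{ on }K,\qquad q_k\eta_j-q_j\eta_k\ge\nu\eta_k\ \text{ on }K\cap\{h\ge h_1\}. \tag{4}$$

### 3.2 An entropy that detects low density

Put $a=w$, $b=-z$, $v=1/\rho$ and $c(h)=\theta\rho h$. Then $h=(a+b)/2$, $dv=-dh/c$ and $dp=c\,dh$. For a smooth entropy pair, the functions $e=\eta/\rho$ and $f=q-u\eta$ satisfy
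$$f_a=ce_a,\qquad f_b=-ce_b,\qquad 4ce_{ab}+c'(h)(e_a+e_b)=0. \tag{5}$$

**Lemma 6.** Let $M\ge3$. On $K_M$ there is a uniform limit $(\eta^\circ,q^\circ)$ of pairs $(1+\eta_g,q_g)$, with $g$ smooth, that has the following properties.

1. $|\eta^\circ-1|+|q^\circ|\le C\sqrt\rho$.
2. $(e,f)=(v-1,-u)$ where $a,b\le1$, and $e=f=0$ where $a,b\ge1$.
3. In $\{a,b>-1,\ h>0\}$, the functions $e,f$ are smooth up to the lines $a=1$ and $b=1$ from each side, and satisfy (5) off these lines.
4. For some $\kappa_0\in(0,1)$, $e>0$ where $1-\kappa_0\le a<1\le b\le M$.

In particular, nondissipative solutions conserve $\eta^\circ$.

*Proof.* Let $Y_\alpha=\xi_+^\alpha/\Gamma(\alpha+1)$ be the Riemann–Liouville distributions. They satisfy
$$Y_{-1}=\delta,\qquad Y_\alpha*Y_\beta=Y_{\alpha+\beta+1},\qquad \xi Y_\alpha=(\alpha+1)Y_{\alpha+1}.$$
Since $\rho=h^{2\lambda+1}$, for $g$ supported in $[1,\infty)$ and $z<1$ we have
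$$\eta_g(w,z)=c_\lambda\Gamma(\lambda+1)\,\big(Y_\lambda*[\,g(\cdot)(\cdot-z)^\lambda]\big)(w). \tag{6}$$
The flux has the same form, with the extra factor $\theta\xi+(1-\theta)u$ inside the brackets.

Let $\psi(w)=(\frac{w+1}{2})^{1/\theta}-1$ for $w\ge1$, and $\psi=0$ otherwise. Define
$$g_+=\frac{(\xi+1)^{-\lambda}}{c_\lambda\Gamma(\lambda+1)}\;Y_{-\lambda-2}*\psi ,$$
cut off smoothly beyond $\xi=M+1$. This distribution is smooth except at $\xi=1$. There it has an expansion in $Y_{j-\lambda-1}(\xi-1)$, $j\ge1$, with arbitrarily smooth remainder. Two consequences follow.

First, (6) and its flux are continuous, vanish for $w\le1$, and are smooth on $\{w\ge1,\ z<1\}$. Also $\eta_{g_+}=\rho-1$ on $\{z=-1,\ w\ge1\}$.

Second, $|\hat g_+(\zeta)|\le C(1+|\zeta|)^{\lambda-1}$. The Bessel-type function $\phi(y)=\int e^{isy}d\mu$ satisfies $|\phi|+|\phi'|\le C(1+|y|)^{-\lambda-1}$. Hence on $K_M$,
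$$\rho\,(|\phi|+|\phi'|)(\zeta h)\le C\sqrt\rho\,(1+|\zeta|)^{-\lambda-1/2}.$$
The formula $\eta_g=\frac{\rho}{2\pi}\int\hat g(\zeta)e^{i\zeta u}\phi(\zeta h)\,d\zeta$ and its analogue for $q_g$ therefore converge absolutely for $g=g_+$. They define the pair on all of $K_M$. It is $O(\sqrt\rho)$, and it is the uniform limit of the pairs obtained by mollifying $g_+$.

Put $g_-(\xi)=g_+(-\xi)$ and
$$\eta^\circ=1-\rho+\eta_{g_+}+\eta_{g_-},\qquad q^\circ=-\rho u+q_{g_+}+q_{g_-}.$$
Properties 1 and 3 and the first half of 2 follow.

On $\{a,b\ge1\}$, $e$ solves (5) and vanishes on both characteristic sides. Uniqueness for the Goursat problem gives $e=0$ there. Then $f$ is constant, and it vanishes at the corner.

Finally, along $\{a=1^-,\ b\ge1\}$ we have $e_b=0$, so (5) gives $(\sqrt c\,e_a)_b=0$. At $b=1$ we have $e_a=v_a<0$. Thus $e_a<0$ along this segment, which proves 4. ∎

### 3.3 From mean to pointwise closeness

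**Proposition 7.** For $\rho_*,\omega>0$ there are $\varepsilon,r_0>0$ with the following property. Let $W:B_1\to K$ be nondissipative, and let $\bar U\in K$ with $\bar\rho\ge\rho_*$. If $\langle|W-\bar U|\rangle_{0,1}\le\varepsilon$, then $|W-\bar U|\le\omega$ on $B_{r_0}$.

*Proof.* By compactness we may fix $\bar U$. Each function $\Psi$ below has a gradient that is a continuous function of $W$ vanishing at $\bar U$. It is uniformly Lipschitz and its gradient is small in $L^1$, so its oscillation tends to zero with $\varepsilon$.

*Step 1: upper bounds.* Fix $k>\bar w$. Let $\partial_x\Psi_1=\bar\rho-\rho$ and $\partial_t\Psi_1=\rho u-\bar\rho\bar u$. Where $\eta_k>0$,
$$\partial_t\Psi_1+\sigma_k\partial_x\Psi_1=\bar\rho(\sigma_k-\bar u)-\rho(\sigma_k-u).$$
This is bounded. Since $u\ge\bar w-h$ and $|\sigma_k-u|\le\theta h$, it is at least $\bar\rho\bar h/2$ when $h$ is small.

Let $\Psi_2$ be the potential of $(\eta_{\bar w},q_{\bar w})$. By (4), for large $N$ the function $\Psi_1+N\Psi_2$ satisfies the hypothesis of Lemma 5 for $(\eta_k,q_k)$. So $\eta_k(W)=0$ on $B_{1/2}$ if $\varepsilon$ is small. That is, $w\le k$ wherever $\rho>0$. Reflection gives the corresponding bound for $-z$.

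*Step 2: lower bounds.* We will choose small numbers $h_1\gg\kappa\gg\kappa'$, in this order. Use the symmetries to arrange $\bar u=0$ and $\bar h=1+\kappa$. By Step 1, on a smaller square,
$$a,b\le\bar h+\kappa'\quad\text{wherever }\rho>0.$$
Take $\eta^\circ$ from Lemma 6 with $M=3$. Define $\Psi$ by $\Psi_x=\rho u$ and $\Psi_t=\bar p-p-\rho u^2$.

We claim that, outside the corner $\{a,b\ge1\}$, $\eta^\circ$ is positive, its speed $\sigma=q^\circ/\eta^\circ$ is bounded, and
$$\Psi_t+\sigma\Psi_x=\bar p-p+\rho u(\sigma-u)\ge\nu>0. \tag{7}$$
For $h\le h_1$ this follows from property 1, provided $h_1$ is small.

Let $h\ge h_1$. By symmetry assume $b\le a$ and $b<1$. Put $h^\circ=\max\{1,(a+1)/2\}$, so that $h<h^\circ\le\bar h-\kappa/4$. Write $c[s,s']$ for the mean of $c$ over $[s,s']$. We show that
$$e>0,\qquad |f|/e\le c[h,h^\circ]. \tag{8}$$

- If $a\le1$, then $e=\int_h^1c^{-1}$ and $|f|=|u|\le1-h$. So (8) follows from the inequality between harmonic and arithmetic means.
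- If $a>1$, then $e-(v-1)$ is smooth and vanishes on $a=1$. Hence $e_b=v_b+O(\kappa)<0$ and $e_{bb}=v_{bb}+O(\kappa)>0$. Both $e$ and $f$ vanish at $b=1$, so (5) gives $e=\int_b^1|e_b|$ and $|f|=\int_b^1c\,|e_b|$. As $c$ increases with $b$ and $|e_b|$ decreases, Chebyshev's integral inequality gives (8).

Now $\rho(\sigma-u)=f/e$, $\ \bar p-p=(\bar h-h)\,c[h,\bar h]$, and $|u|\le\bar h-h+\kappa'$. The expression in (7) is therefore at least
$$(\bar h-h)\big(c[h,\bar h]-c[h,h^\circ]\big)-C\kappa' .$$
Since $c$ is strictly increasing, the first term has a positive lower bound independent of $\kappa'$. The claim follows for small $\kappa'$.

For small $\varepsilon$, Lemma 5 gives $\eta^\circ(W)=0$ on a smaller square. There $1\le a,b\le1+2\kappa$. Taking $\kappa$ small in terms of $\omega$ completes the proof. ∎

### 3.4 The Liouville theorem

**Proposition 8.** A nondissipative solution $W:\mathbb R^2\to K$ with $h\ge h_0>0$ is constant.

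*Proof.* By reflection it suffices to show that $w$ is constant. Suppose it is not, and let $w_0=\operatorname{ess\,inf}w$. Choose
$$w_0<k<k'<\operatorname{ess\,sup}w ,$$
with $k'$ close to $w_0$. Use the symmetries to move the corner of Lemma 6 to $(w,z)=(k,k-h_0)$. The required value of $M$ can be chosen independently of $k$.

On the states of $W$ with $w\le k'$ we have $z\le k'-2h_0<k-h_0$. By properties 2 and 4, on those states
$$\eta^\circ>0\ \text{ if }w<k,\qquad \eta^\circ=q^\circ=0\ \text{ if }w\ge k. \tag{9}$$

Let $\Phi$ be the potential of $(\eta_k,q_k)(W)$. Proposition 7, applied at a Lebesgue point, gives a square on which $w<k$. There $\Phi$ is constant, and we normalize this constant to be $0$.

The closed set $S=\operatorname{supp}\eta_{k'}(W)$ is nonempty. By (4) and Lemma 5, each of its points lies on a curve, defined for all times, along which $\Phi$ increases at rate at least $\nu$. In particular $\Phi$ takes both signs, so
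$$\{\Phi=0\}=\{X_-(t)\le x\le X_+(t)\}$$
with $X_\pm$ finite and Lipschitz.

Each such curve passes from $\{\Phi<0\}$ to $\{\Phi>0\}$ in a single instant. At that instant $X_-=X_+$. Consequently $X_-=X_+$ at some time, and $S$ meets $\{\Phi=0\}$ only at such times.

Let $J$ be the maximal open time interval on which $X_-<X_+$ and which contains the times of our square. It has a finite endpoint.

Outside $S$ we have $w\le k'$. By (9), at almost every such point either $(\eta^\circ,q^\circ)$ or $\nabla\Phi$ vanishes. Thus $\psi(\Phi)(\eta^\circ,q^\circ)$ is divergence free outside $S$ for every $\psi\in C^1$. Let $\psi$ converge boundedly to the indicator of $\{0\}$. It follows that $1_{\{\Phi=0\}}(\eta^\circ,q^\circ)$ is divergence free on $J\times\mathbb R$. Therefore
$$\int_{X_-(t)}^{X_+(t)}\eta^\circ(W)\,dx$$
is constant for a.e. $t\in J$. It is positive because of our square, but it tends to zero at the finite endpoint of $J$. This is a contradiction. ∎

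## 4. ε-regularity for grid solutions

For a grid solution put
$$U_{P,r}=\langle U\rangle_{P,r},\qquad O(P,r)=\langle|U-U_{P,r}|\rangle_{P,r},\qquad \Theta(P,r)=D(B_r(P))/r .$$
Let $\rho_{P,r}$ be the first component of $U_{P,r}$.

### 4.1 Down to the mesh scale

**Lemma 9.** For $\rho_*,\omega>0$ there is $\beta>0$ with the following property. Suppose $\ell\le r\le R$ and $O(P,R)\le\beta$. Suppose also that $\Theta(P,s)\le\beta$ and $\rho_{P,s}\ge\rho_*$ for all $s\in[r,R]$. Then $O(P,r)\le\omega$.

*Proof.* We may assume that $\omega$ is smaller than the $\varepsilon$ of Proposition 7 for accuracy $\rho_*/2$. Take counterexamples with $\beta_n\to0$. Let $s_n\in[r_n,R_n]$ be the largest radius with $O(P_n,s_n)\ge\omega$. Since $O(P,s)\le2(R/s)^2O(P,R)$, we have $R_n/s_n\to\infty$.

Rescale $B_{s_n}(P_n)$ to $B_1$. The meshes are at most $1$, and the dissipation tends to zero locally. Lemma 4 gives a nondissipative limit on $\mathbb R^2$ with
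$$O(0,1)\ge\omega,\qquad O(0,s)\le\omega\ \text{ and }\ \rho_{0,s}\ge\rho_*\quad\text{for all }s\ge1 .$$
Proposition 7, applied on arbitrarily large squares, gives $\rho\ge\rho_*/2$ everywhere. By Proposition 8 the limit is constant, which contradicts $O(0,1)\ge\omega$. ∎

### 4.2 Back up from the mesh scale

Let $Z=[-\frac1{50},-\frac1{100}]\times[-\frac12,\frac12]$, where the first coordinate is time.

**Lemma 10.** For $\rho_*,\omega>0$ there is $\varepsilon>0$ with the following property. Suppose $\ell\le\varepsilon$, $\bar U\in K$, $\langle|U-\bar U|\rangle_{0,1}\le\varepsilon$, and
$$\rho_{P,r}\ge\rho_*\qquad\text{for all }P\in Z,\ r\in[\ell,\tfrac18].$$
Then $|U-\bar U|\le\omega$ on $B_{1/200}$, and $\mathrm{TV}\le C(\gamma)$ on its horizontal sections.

*Proof.* *Step 1: a good time.* By Lemma 4, $D(B_{3/4})\to0$ as $\varepsilon\to0$, uniformly over the solutions considered. Apply the weak-type maximal inequality to the time marginal of $D$ on $B_{3/4}$, and move to the nearest grid time. This gives a grid time $\tau\in[-\frac1{50},-\frac1{100}]$ such that
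$$\Theta((\tau,x),r)\le C\,D(B_{3/4})\qquad\text{for }|x|\le\tfrac12,\ \ \ell\le r\le\tfrac18 .$$
By Lemma 9, for the same $x$ and $r$,
$$O((\tau,x),r)\le\beta, \tag{10}$$
where $\beta\to0$ as $\varepsilon\to0$. In particular, the means over two such squares of equal radius $r$, with centers at most $r$ apart, differ by at most $C\beta$.

*Step 2: doubling.* Fix $\omega'>0$, small in terms of $\rho_*$, $\delta_1$ and $\omega$. We claim that, if $\beta$ is small enough, then for every $r=2^j\ell\le10^{-3}$,
$$|U(\tau+r,y)-U_{(\tau,x),r}|\le\omega'\qquad\text{for }|x|\le\tfrac12-20r,\ \ |y-x|\le r/4 . \tag{11}$$

For $r=\ell$, consider the local solution at a node $x_i$. If it is a GL solution, then (10) and Lemma 2 show that at time $\tau+\ell$ it is uniformly close to $U_{(\tau,x_i),\ell}$ on $|y-x_i|\le\ell/2$. If it is a Riemann solution, its two initial states each occupy a fixed fraction of the square. Both are then within $C\beta$ of the mean, and the same conclusion holds. Neighboring means are close, and averaging preserves closeness to a constant. This proves (11) for $r=\ell$.

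Assume (11) for $r$, and let $|x|\le\frac12-40r$. On $[x-5r,x+5r]$, the function $U(\tau+r)$ is within $\omega'+C\beta$ of $U_{(\tau,x),r}$. It is therefore $\delta_1$-flat there. By Lemma 3, $U$ is a GL solution on $[\tau+r,\tau+2r]\times(x-r,x+r)$. Now (10) at radius $2r$ and the rescaled Lemma 2 give (11) for $2r$. The smallness required of $\beta$ does not depend on $j$.

*Step 3: conclusion.* Take $r=2^j\ell\in(\frac12\cdot10^{-3},10^{-3}]$. The means in (11) are within $C\varepsilon$ of $\bar U$. Hence $|U(\tau+r)-\bar U|\le2\omega'$ on $[-0.4,0.4]$.

By Lemma 3, $U$ agrees on $B_{1/200}$ with the GL solution starting from these data at time $\tau+r\le-0.009$. Both conclusions follow from (F3). ∎

### 4.3 Excluding pockets of low density

**Proposition 11.** For $\rho_0>0$ there are $\rho_*,\varepsilon>0$ with the following property. If $\ell\le\varepsilon$, $\bar U\in K$, $\bar\rho\ge\rho_0$ and $\langle|U-\bar U|\rangle_{0,1}\le\varepsilon$, then
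$$\rho_{P,r}\ge\rho_*\qquad\text{for all }P\in B_{2/3},\ r\in[\ell,\tfrac18].$$

*Proof.* *Step 1: the momentum potential.* Let
$$G(U)=\big(-p-\rho u(u-\bar u),\ \rho(u-\bar u)\big).$$
Then $G(\bar U)=(-\bar p,0)$ and $|G(U)|\le C\rho$. Conservation of mass and momentum gives a function $\Psi$ with $\nabla_{t,x}\Psi=G(U)$ in each strip. Averaging preserves cell integrals, so we can take $\Psi$ continuous at the grid nodes. Then
$$|\Psi(P)-\Psi(P')|\le C(|P-P'|+\ell).$$

Rescale a square $B_r(P)$ to unit size. By (3), the jumps of $\Psi$ contribute to its gradient a measure of mass $O((\ell/r)^{1/d})$. The Arzelà–Ascoli theorem then gives, uniformly for $U'\in K$ and $P'\in B_r(P)$,
$$|\Psi(P')-\Psi(P)-G(U')\cdot(P'-P)|\le o(1)\,r\quad\text{as}\quad \ell/r+\langle|U-U'|\rangle_{P,r}\to0. \tag{12}$$

*Step 2: constants.* Put $p_0=p(\rho_0)$. Make the following choices in order.

1. Choose $\rho_*<\rho_0/3$ so that $|G(U')|\le p_0/400$ whenever $\rho'\le3\rho_*$.
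2. Let $\varepsilon_1$ be given by Lemma 10 for $\rho_*$ and accuracy $\rho_*$.
3. Choose $N\ge\max\{200,1/\varepsilon_1\}$ and $\omega\le\min\{\varepsilon_1,\rho_*/N^2\}$. Take them so that the $o(1)$ in (12) is at most $p_0/400$ when $r\ge N\ell$ and the mean deviation is at most $\omega$.
4. Let $\beta$ be given by Lemma 9 for $\rho_*$ and $\omega$.

The number $\varepsilon$ is chosen last. By Lemma 4, $D(B_{7/8})\to0$ as $\varepsilon\to0$.

*Step 3: a thin point has an earlier thin point.* Call $P$ *thin* if $\rho_{P,s}<\rho_*$ for some $s\in[\ell,\frac18]$. For a thin point $P\in B_{3/4}$ define
$$R=\sup\{s\in[\ell,\tfrac18]:\ \Theta(P,s)>\beta\ \text{ or }\ \rho_{P,s}\le2\rho_*\},\qquad r=NR .$$
As $\varepsilon\to0$, both $R$ and $O(P,\frac18)$ tend to zero uniformly in $P$. We may therefore assume $r\le10^{-3}$ and $O(P,\frac18)\le\beta$. Lemma 9 gives $O(P,r)\le\omega$. Also $\rho_{P,r}>2\rho_*$ and $r\ge N\ell$.

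Suppose $P+rZ$ contained no thin point. Lemma 10, applied on $B_r(P)$ with the state $U_{P,r}$, would give $\rho\ge\rho_*$ on $B_{r/200}(P)\supset B_R(P)$. At radii larger than $R$ the mean density exceeds $2\rho_*$. So $P$ would not be thin.

Hence there is a thin point $P'$ with
$$r/100\le t_P-t_{P'}\le r/50,\qquad |x_P-x_{P'}|\le r/2 .$$
By the definition of $R$, one of two cases holds.

- *Low density:* $\rho_{P,R}\le2\rho_*$. Then $\rho_{P,r}\le2\rho_*+N^2\omega\le3\rho_*$. By (12),
$$|\Psi(P)-\Psi(P')|\le p_0r/200\le\tfrac12p_0\,(t_P-t_{P'}).$$
- *Dissipation:* $D(B_r(P))\ge\beta r/(2N)$. Here we use only $|\Psi(P)-\Psi(P')|\le C(t_P-t_{P'})$.

*Step 4: the chain.* Suppose some $P_0\in B_{2/3}$ is thin. Repeat Step 3 to obtain $P_1,\dots,P_n$, stopping as soon as $T=t_{P_0}-t_{P_n}\ge10^{-3}$. Each step lasts at least $N\ell/100$, so the process stops. Since $T\le1.1\cdot10^{-3}$ and the horizontal displacement is at most $50T$, the chain stays in $B_{3/4}$.

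Consider the steps in the dissipation case. Apply Vitali's covering lemma to their time intervals $(t_{P_i}-r_i,t_{P_i}+r_i)$. The selected squares are disjoint, so the total duration of these steps is at most
$$\frac{12N}{\beta}\,D(B_{7/8})=o(1)\qquad(\varepsilon\to0).$$
Summing over all steps gives
$$|\Psi(P_0)-\Psi(P_n)|\le\tfrac12p_0T+o(1).$$
On the other hand, (12) on $B_1$ with $U'=\bar U$ gives
$$|\Psi(P_0)-\Psi(P_n)|=\bar p\,T+o(1)\ge p_0T+o(1).$$
For small $\varepsilon$ this is a contradiction. ∎

## 5. Proof of the Theorem

Run the scheme from $U_0$ with meshes $\ell_n\to0$. For periodic data take $\ell_n=L/n$; the grid solutions are then periodic by Lemma 1.

By Lemma 4, a subsequence converges in $L^1_{loc}$ to an entropy solution $U$ with values in $K$. The averaged data converge to $U_0$, and the estimates of §2.3 hold up to $t=0$. So the entropy inequalities hold with initial data $U_0$.

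We keep the normalization $A=A(\gamma)$. Undoing it changes only the aspect ratio of squares and the constants that may depend on $A$.

**Proof of (a).** Rescale $B_r(P)$ to $B_1$. For large $n$, the grid solutions have small mesh and mean deviation at most $2\varepsilon$. Proposition 11 supplies the density hypothesis of Lemma 10, and Lemma 10 gives both bounds on $B_{1/200}$. They pass to the limit for a.e. time by lower semicontinuity, and to every time by weak continuity.

**Proof of (b).** Let $\Omega$ be the open set of points near which $\rho$ is bounded away from zero and the horizontal sections of $U$ have uniformly bounded variation. By the equation, $U\in BV_{loc}(\Omega)$. By (a), every Lebesgue point with $\rho>0$ lies in $\Omega$. Thus $\rho=0$ a.e. on $\mathcal V$. Put $\Sigma=\{t>0\}\setminus(\Omega\cup\mathcal V)$.

We claim that for each $\rho_0>0$ there is $\beta>0$ such that
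$$\rho\ge\rho_0\text{ on }B_r(P)\quad\text{and}\quad D(B_r(P))\le\beta r\qquad\Longrightarrow\qquad P\in\Omega .$$
Otherwise take counterexamples with $\beta_n\to0$, and rescale the squares of radius $\sqrt{\beta_n}\,r_n$ to unit size. The rescaled solutions have $\rho\ge\rho_0$ and total dissipation at most $\sqrt{\beta_n}$ on $B_{1/\sqrt{\beta_n}}$. By Lemma 4 and Proposition 8, a subsequence converges to a constant. Then (a) gives $P_n\in\Omega$ for large $n$, a contradiction.

Let $F\subset\{t>0\}\setminus\mathcal V$ be compact. The density is bounded below on a relatively compact neighborhood $F'$ of $F$. By the claim, $D(B_r(P))>\beta r$ for all $P\in\Sigma\cap F$ and all small $r$. Vitali's covering lemma gives
$$\mathcal H^1(\Sigma\cap F)\le C\,D(F')/\beta<\infty .$$

**Proof of (c).** Let $\bar U$ be the conserved mean. We use the rescaling argument of Chen and Frid [10]. Take any sequence of periodic entropy solutions with values in $K$, and points $(t_n,x_n)$ with $t_n/L_n\to\infty$. Rescale $B_{t_n/2}(t_n,x_n)$ to $B_1$. The periods tend to zero, so the differences between the solutions and their means tend to zero weakly. By Lemma 4 they tend to zero strongly.

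Hence, for $t\ge CL$, the hypothesis of (a) holds on every square $B_{t/2}(t,x)$, with $\omega=\bar\rho/2$. So $\rho(t,\cdot)\ge\bar\rho/2$, and the variation on every interval of length $t/200$ is at most $C(\gamma)$. For $t\ge400L$ such an interval contains at least $t/(400L)$ periods. This gives the decay estimate. The estimate is invariant under $(x,u,h)\mapsto(sx,su,sh)$, so its constant does not depend on $A$.

**Proof of (d).** Since $\bar\rho>0$, the flux of $\eta_*(\cdot|\bar U)$ is bounded on $K$ by a multiple of $\eta_*(\cdot|\bar U)$. The entropy inequality gives $\int\eta_*(U(t)|\bar U)\,dx\le E$. Therefore
$$\langle|U-\bar U|\rangle_{(t,x),t/2}\le C(E/t)^{1/d}\qquad\text{for all }x .$$
Part (a) now yields the density bound, the local variation bound and the uniform convergence.

If $U_0=\bar U$ outside an interval of length $L$, then $E\le CL$. The same entropy inequality, integrated over cones, shows that $U(t)=\bar U$ outside an interval of length $L+Ct$. The local variation bound then gives $\mathrm{TV}(U(t);\mathbb R)\le C$ for $t\ge CL$. ∎
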